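\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\e}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\HIS}{\#\mathsf{HyperIndSet}(k,\Delta)}
\newcommand{\Gin}{G^{\mathrm{in}}}
\newcommand{\Gout}{G^{\mathrm{out}}}

\title{Counting Independent Sets in Hypergraphs of Odd Arity\\ up to the Uniqueness Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the approximate counting of independent sets in hypergraphs of maximum degree $\Delta$ whose edges have size at least $k$. For even $k$, the problem is known to be NP-hard once $\Delta\geq(\e+o(1))2^{k/2}$. We show that for odd $k$ the tractable range extends beyond this point. There is a deterministic FPTAS whenever $\Delta\leq(c_*-o(1))2^{k/2}$, where $c_*=3.162\ldots$ is an explicit constant. Earlier deterministic algorithms required $\Delta=O(2^{k/2}/k)$, and earlier randomised algorithms required $\Delta\le c\,2^{k/2}$ for a small constant $c$.

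We prove that $(c_*+o(1))2^{k/2}$ is exactly the threshold for uniqueness of the Gibbs measure on all such hypergraphs. We also show that, for large odd $k$, the problem is NP-hard when $\Delta\geq 3.36\cdot2^{k/2}$. The previous constant was $\e\sqrt2=3.844\ldots$.
\end{abstract}

\section{Introduction}

We give a method for proving correlation decay with a sharp constant when strong spatial mixing fails, and we use it to count independent sets in hypergraphs. An independent set of a hypergraph $H=(V,\cF)$ is a subset of $V$ that contains no edge $f\in\cF$.

\begin{description}\itemsep0pt
\item[\normalfont\it Name] $\HIS$.
\item[\normalfont\it Instance] A hypergraph $H$ in which every vertex lies in at most $\Delta$ edges and every edge has at least $k$ vertices.
\item[\normalfont\it Output] The number $Z(H)$ of independent sets of $H$.
\end{description}

For graphs, Weitz \cite{Weitz} gave an FPTAS when $\Delta\le5$, and Sly \cite{Sly} proved hardness when $\Delta=6$. Liu and Lu \cite{LL} extended the algorithm to hypergraphs. For $\Delta\geq6$, strong spatial mixing fails whatever the value of $k$, because occupying vertices shrinks the edges through them. Bez\'akov\'a, Galanis, Goldberg, Guo and \v{S}tefankovi\v{c} \cite{BGGGS} overcame this by amortising against the shrunken edges. They obtained an FPTAS for $(k,\Delta)=(3,6)$ and for $k\geq\Delta\geq200$. Using a reduction from \cite{BDK} and the theorem of Sly and Sun \cite{SS}, they also proved NP-hardness of approximation for
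\begin{equation}\label{eq:oldhard}
\Delta\geq(\e+o(1))\,2^{\lceil k/2\rceil}.
\end{equation}

Later algorithms came much closer to \eqref{eq:oldhard}. Hermon, Sly and Zhang \cite{HSZ} gave an FPRAS for $k$-uniform hypergraphs with $\Delta\le c\,2^{k/2}$, where $c$ is a small absolute constant. Feng, Guo, Wang, Wang and Yin \cite{FGWWY} gave an FPTAS for $\Delta$ of order $2^{k/2}/k^2$. The counting local lemma of Liu, Wang, Yin, Zhang and Zhou \cite{LWYZZ} (see also \cite{JMP}) gives an FPTAS for $\Delta$ of order $2^{k/2}/k$.

For odd $k$ there are two natural guesses for the threshold. One is $\e\,2^{k/2}$, by analogy with \eqref{eq:oldhard} for even $k$. The other is $\e\,2^{(k+1)/2}$, which is \eqref{eq:oldhard} itself. We show that neither is right, unless $\mathrm{NP}=\mathrm{RP}$. Let $\xi=0.4978\ldots$ be the unique root in $(0,1)$ of
\[
2\,\e^{1-\xi}(1+\ln\xi)=1,\qquad\text{and let}\qquad c_*=\sqrt2\,\xi\,\e^{2-\xi}=3.162\ldots.
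\]

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a $k_0$ such that, for all odd $k\geq k_0$ and all $\Delta\leq(c_*-\varepsilon)2^{k/2}$, there is an FPTAS for $\HIS$.
\end{theorem}

The edges may be arbitrarily large and may overlap in any way. The constant $c_*$ is the exact point at which correlations stop decaying in the worst case.

\begin{theorem}\label{thm:uniq}
For every $\varepsilon>0$ the following hold for all sufficiently large odd $k$.
\begin{enumerate}
\item If $\Delta\le(c_*-\varepsilon)2^{k/2}$, then every countable hypergraph with maximum degree at most $\Delta$ and finite edges of size at least $k$ has a unique Gibbs measure.
\item If $\Delta\ge(c_*+\varepsilon)2^{k/2}$, then some $k$-uniform hypergraph with maximum degree at most $\Delta$ has more than one Gibbs measure.
\end{enumerate}
\end{theorem}

We also improve \eqref{eq:oldhard}. The hard instances have edges of sizes $k$ and $k+1$.

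\begin{theorem}\label{thm:hard}
For all sufficiently large odd $k$ and all $\Delta\geq3.36\cdot2^{k/2}$, approximating $\HIS$ is NP-hard, even to within a factor $C^{|V|}$ for some $C=C(k)>1$.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:hard} locate the computational threshold for large odd $k$ to within a factor $1.063$. We do not close this gap. Our results are asymptotic in $k$ and say nothing new about small values such as $k=3$.

The algorithm solves a linear program made of local identities between partition functions. Linear programs were introduced to this area by Moitra \cite{Moitra} and developed in \cite{WY,CFGZZ}. To show that any two solutions of our program nearly agree, we consider the sub-instance on which a weighted difference between them is largest. The weight counts the vertices that have been removed from edges, an idea taken from the ``deficits'' of \cite{BGGGS}. Extremality forces the shrunken edges of this sub-instance to have size close to $k/2$ and small degree.

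On such sub-instances we run a Weitz-type recursion for the probability that a whole set of vertices is occupied. A random clean-up after each step keeps the shrunken edges sparse. For large $k$ the recursion takes the form $x=\lambda\exp(-\sum_ix_i)$, as in the work of Michelen and Perkins on repulsive gases \cite{MP}. Parity matters because an edge of odd size cannot be split evenly, so two values of $\lambda$ have to be tracked together.

\subsection{Outline of Paper}
Section~\ref{sec:prelim} defines the linear program. Section~\ref{sec:outline} derives Theorem~\ref{thm:main} and the first part of Theorem~\ref{thm:uniq} from two technical lemmas, which are proved in Section~\ref{sec:decay}. Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}, and Section~\ref{sec:nonuniq} proves the second part of Theorem~\ref{thm:uniq}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $k=2m-1$ and $u=2^{-m}$. The function $2\e^{1-t}(1+\ln t)$ increases from $-\infty$ to $2$ on $(0,1)$, so $\xi$ is well defined. Put
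\[
a=\xi\e^{2-\xi}=2.236\ldots,\qquad p=1+\ln\xi=0.302\ldots.
\]
Then $c_*2^{k/2}=a/u$, and
\begin{equation}\label{eq:const}
\e^{\xi-2}=\xi/a,\qquad \e^{\xi-p-1}=1/a,\qquad 2p/\e=\xi/a,\qquad (ap+1)/2<0.85 .
\end{equation}

\subsection{Gibbs Measures}
A \emph{Gibbs measure} of a countable hypergraph is the law of a random independent set $I$ with the following property. For every finite $U\subseteq V$, given $I\setminus U$, the set $I\cap U$ is uniform among the choices that make $I$ independent. If finite sets $V_d$ increase to $V$, then every limit point of the uniform measures on the independent subsets of $V_d$ is a Gibbs measure. For finite $H$ the only Gibbs measure is the uniform one.

\subsection{Trimmings}
A \emph{trimming} of $H$ is a family $G=(G_f)_{f\in\cF}$ with $G_f\subseteq f$. We call the sets $G_f$ the edges of $G$, and we say that $G_f$ is \emph{trimmed} if $G_f\neq f$. We identify $H$ with the trimming that has no trimmed edge. Write $G'\preceq G$ if $G'_f\subseteq G_f$ for all $f$.

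For a finite set $T\subseteq V$, let $G/T=(G_f\setminus T)_{f\in\cF}$. For $T\subsetneq G_f$, let $G[f\to T]$ be obtained from $G$ by replacing $G_f$ with $T$.

Given a Gibbs measure, let $\mu(G)$ be the probability that $I$ contains no edge of $G$. Then
\begin{equation}\label{eq:A}
\mu(G)=\mu(G[f\to T])+2^{-|T|}\mu(G/T)\qquad\text{for }T\subsetneq G_f.
\end{equation}
Indeed, the first term covers the case $T\not\subseteq I$. The event defining $\mu(G/T)$ depends only on $I\setminus T$, and on this event all $2^{|T|}$ values of $I\cap T$ are equally likely. So the second term covers the case $T\subseteq I$. For the same reason, $\Pr(R\subseteq I)=2^{-|R|}\mu(H/R)$ for every finite set $R$.

\subsection{The Linear Program}
Fix a finite root set $R\subseteq V$. A \emph{cluster} is a set obtained from $R$ by finitely many steps, each of which takes the union with an edge of $H$ that meets the current set. The \emph{span} $s(G)$ is the least value of $|\Lambda\setminus R|$ over clusters $\Lambda\supseteq\bigcup_f(f\setminus G_f)$. It is infinite if there is no such cluster.

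Thus $s(H/R)=0$, and $G'\preceq G$ implies $s(G)\le s(G')$. If $G_f$ is trimmed, then a cluster for $G$ already contains the non-empty set $f\setminus G_f$, so $f$ can be added to it. Hence
\begin{equation}\label{eq:span}
s\Big(G\big/\bigcup\nolimits_iG_{f_i}\Big)\le s(G)+\sum\nolimits_i|G_{f_i}|\qquad\text{if all the $G_{f_i}$ are trimmed.}
\end{equation}

Let $\cS_L=\{G:s(G)\le L\}$. Let $\cS_L^+$ consist of $\cS_L$ and all trimmings $G/T$ such that $G[f\to T]\in\cS_L$ for some $f$.

\begin{definition}
An \emph{$L$-solution} is a function $\nu:\cS_L^+\to[0,1]$ such that $\nu(H)=1$, $\nu(G')\le\nu(G)$ whenever $G'\preceq G$, and $\nu$ satisfies \eqref{eq:A} whenever $G[f\to T]\in\cS_L$.
\end{definition}

Every Gibbs measure gives an $L$-solution. Taking $T=\emptyset$ in \eqref{eq:A} shows that an $L$-solution vanishes on each $G\in\cS_L$ that has an empty edge.

A cluster $\Lambda$ can be recovered by exploring it from $R$ and recording, at each vertex, which of its edges lie inside $\Lambda$. So there are at most $2^{\Delta(L+|R|)}$ clusters with $|\Lambda\setminus R|\le L$. Each accounts for at most $2^{\Delta(L+|R|)}$ trimmings. A triple $(G,f,T)$ is determined by the pair $(G,G[f\to T])$. Therefore the $L$-solutions are the feasible points of a linear program with $2^{O(\Delta(L+|R|))}$ variables and constraints. For finite $H$, the same enumeration constructs the program in time polynomial in this number and in the size of $H$.

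\section{Proof Outline}\label{sec:outline}

Fix $\theta\in[1/2,1)$. In this section and the next, the edges of $H$ have size at least $k$, and its degrees are at most the real number $\Delta=\theta a/u$. In particular, $\Delta u<3$. Our goal is the following lemma.

\begin{lemma}\label{lem:stable}
Let $k$ be odd and sufficiently large in terms of $\theta$, and let $\gamma=8^{-k}$. Any two $L$-solutions $\nu_1,\nu_2$ satisfy
\[
|\nu_1(H/R)-\nu_2(H/R)|\le 3\,\e^{|R|}\,\e^{-\gamma L}.
\]
\end{lemma}

We will choose constants $\rho$, $\alpha\in(0,1/10]$ and $N$, in this order, depending only on $\theta$. The constants in $O(\cdot)$ are absolute. A term $o(1)$ tends to $0$ as $k\to\infty$ with $\theta,\rho,\alpha,N$ fixed, uniformly in everything else.

\subsection{A framework for bounding the error}\label{sec:frame}

Put $\nu=(\nu_1+\nu_2)/2$ and $D=(\nu_1-\nu_2)/2$. Then $\nu$ is an $L$-solution, $D$ satisfies \eqref{eq:A}, $D(H)=0$ and $|D|\le\nu$. Define the \emph{deficit} and the \emph{weight} of a trimming by
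\[
\delta(G)=u\sum_f\min\Big\{1,\frac{3|f\setminus G_f|}{k}\Big\},\qquad w(G)=\e^{\alpha\delta(G)}\nu(G)^{1-\alpha}.
\]
Note that $w\geq\nu$, and that the degree bound gives
\begin{equation}\label{eq:deficit}
\delta(G/T)\le\delta(G)+9|T|/k.
\end{equation}

Let $G^*$ maximise $|D(G)|\,\e^{-\gamma s(G)}/w(G)$ over all $G\in\cS^+_L$ with $\nu(G)>0$, and call the maximum $\Theta$. We have $|D(H/R)|\le\Theta\,\e^{|R|}$ and $\Theta\le\e^{-\gamma s(G^*)}$. So Lemma~\ref{lem:stable} holds if $\Theta=0$ or $s(G^*)>L-2^k$. For the rest of this subsection and throughout Section~\ref{sec:decay}, we assume for contradiction that
\[
\Theta>0\qquad\text{and}\qquad s(G^*)\le L-2^k.
\]

Rescale $D$ by a positive constant so that
\begin{equation}\label{eq:max}
|D(G^*)|=w(G^*),\qquad |D(G)|\le\e^{\gamma(s(G)-s(G^*))}w(G)\quad\text{for all }G\in\cS_L^+.
\end{equation}
Call $G$ \emph{near} if $s(G)\le s(G^*)+2^k$. If $G'$ is near and $G'\preceq G$, then $G$ is near. Every near trimming lies in $\cS_L$ and satisfies
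\begin{equation}\label{eq:near}
|D(G)|\le(1+2\cdot4^{-k})\,w(G).
\end{equation}

Call a set \emph{short} if it has at most $m+\sqrt k$ vertices, and \emph{long} otherwise. A short edge $G_f$ has lost at least $k/3$ vertices. It therefore contributes exactly $u$ to $\delta(G)$, and shrinking it further does not change the deficit.

\begin{definition}
A trimming $G$ is \emph{$M$-sparse} if every trimmed edge $G_f$ is short and satisfies $2^{-|G_f|}\le Mu$, and every vertex lies in at most $M$ trimmed edges $G_f$.

For $0\le j\le N+1$, let $M_j=k^{2\cdot5^j}$. A \emph{pair of level $j$} is a pair $(G,T)$ such that $s(G/T)\le s(G^*)+(j+1)2^{3k/4}$, the trimming $G$ is $M_j$-sparse with $\nu(G)>0$, and $T$ is a short set with $2^{-|T|}\le M_ju$.
\end{definition}

For such a pair, $G$ and $G/T$ are near. Write $\Phi=D/\nu$ and $W=w/\nu=\e^{\alpha\delta}\nu^{-\alpha}$, and associate with the pair the two numbers
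\[
x=2^{-|T|}\,\frac{\nu(G/T)}{\nu(G)},\qquad y=2^{-|T|}\,\frac{|D(G/T)-\Phi(G)\nu(G/T)|}{w(G)}.
\]
Here $x\le2^{-|T|}=o(1)$ plays the role of the probability that $T$ is occupied, and $y$ measures how much the two solutions disagree about it. If $G'=G[f\to T]$ is near, then \eqref{eq:A} gives
\begin{equation}\label{eq:onestep}
\nu(G')=(1-x)\nu(G),\qquad |\Phi(G')-\Phi(G)|=\frac{W(G)\,y}{1-x}.
\end{equation}

The next two lemmas are proved in Section~\ref{sec:decay}.

\begin{lemma}\label{lem:sparse}
For any fixed $\alpha\in(0,1/10]$ and all large $k$, the trimming $G^*$ is $k^2$-sparse.
\end{lemma}

\begin{lemma}\label{lem:decay}
The constant $\alpha$ can be chosen so that, for all large $k$, every pair of level $0$ satisfies $y\le\frac{\alpha}{4}(x+u)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Pass from $H=G^{(0)}$ to $G^*=G^{(r)}$ by changing one edge at a time, so that $G^{(i)}=G^{(i-1)}[f_i\to T_i]$ with $T_i=G^*_{f_i}$. By Lemma~\ref{lem:sparse} and \eqref{eq:span}, each $(G^{(i-1)},T_i)$ is a pair of level $0$. Let $x_i,y_i$ be its numbers, and let $W_i=W(G^{(i)})$. Then
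\[
W_i=W_{i-1}\,\e^{\alpha u}(1-x_i)^{-\alpha}\geq W_{i-1}\big(1+\alpha(x_i+u)\big).
\]
Since $\Phi(H)=0$, equation \eqref{eq:onestep} and Lemma~\ref{lem:decay} give
\[
W_r=|\Phi(G^*)|\le\sum_i2W_{i-1}y_i\le\frac12\sum_i(W_i-W_{i-1})<W_r .
\]
This is the required contradiction.
\end{proof}

\subsection{Proof of the main theorems}

We may assume that $\varepsilon\le1$, and we take $\theta=1-\varepsilon/c_*$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ have $n$ vertices, and let $\eta\in(0,1)$ be the desired relative error. For a vertex $v$, let $H-v$ be obtained by deleting $v$ and all edges that contain it. This is again an instance of the problem, and
\[
\frac{Z(H-v)}{Z(H)}=\Pr(v\notin I)=1-\tfrac12\mu(H/\{v\})\geq\tfrac12 .
\]
Take $R=\{v\}$ and $L=O(\gamma^{-1}\log(2n/\eta))$, and find any $L$-solution by linear programming. For fixed $k$ this takes time polynomial in $n/\eta$. Since $\mu$ is also an $L$-solution, Lemma~\ref{lem:stable} shows that we obtain $\mu(H/\{v\})$ to within $\eta/(4n)$. Deleting the vertices one by one and multiplying the estimated ratios gives $Z(H)$ to within a factor $1\pm\eta$.
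\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniq}, part 1]
Two Gibbs measures give $L$-solutions for every $L$ and $R$. By Lemma~\ref{lem:stable} they agree on $\Pr(R\subseteq I)$ for every finite $R$. These probabilities determine the measure.
\end{proof}

\section{Bounding the decay rate}\label{sec:decay}

\subsection{Two local operations}

The first operation shrinks edges. It has little effect as long as the edges stay large.

\begin{lemma}\label{lem:shrink}
Let $G'\preceq G$ with $G'$ near, and let $\beta=\sum_{f:G'_f\ne G_f}2^{-\min\{|G'_f|,k\}}$. Then
\[
0\le\nu(G)-\nu(G')\le\beta\,\nu(G),\qquad |D(G)-D(G')|\le6\beta\,\e^{\alpha\delta(G')}\nu(G)^{1-\alpha}.
\]
\end{lemma}
\begin{proof}
Change the edges one at a time. Every intermediate trimming has deficit at most $\delta(G')$ and $\nu$-value at most $\nu(G)$. So it suffices to treat $G'=G[f\to T]$.

By \eqref{eq:A}, the two differences are $2^{-|T|}\nu(G/T)$ and $2^{-|T|}D(G/T)$. We have $\nu(G/T)\le\nu(G)$, which gives the first claim. Also $s(G/T)\le s(G'/T)\le s(G')+|T|$. By \eqref{eq:deficit} and \eqref{eq:max}, and since $9\alpha+\gamma k\le1$, we get $|D(G/T)|\le2\e^{|T|/k}w(G)$. Finally, $2\e^{t/k}2^{-t}\le6\cdot2^{-\min\{t,k\}}$ for all $t\geq0$.
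\end{proof}

The second operation is random. Fix a \emph{base} trimming $B$, and let $G\preceq B$. Call an edge $G_f$ \emph{active} if $G_f\neq B_f$. To \emph{decouple} a vertex $v$ means to replace $G$ by one of the following two trimmings, each with probability $1/2$.
\begin{itemize}
\item In $\Gin$, the vertex $v$ is removed from every active edge.
\item In $\Gout$, every active edge $G_f$ that contains $v$ is reset to $B_f$.
\end{itemize}
In effect, the active edges now see an independent fair coin in place of $v$. We write $G/v$ for $G/\{v\}$.

\begin{lemma}\label{lem:decouple}
Suppose that $B$ is $M$-sparse with $M\geq1$, that all active edges of $G$ are short, and that $G/v$ is near. Let $G'$ be the result of decoupling $v$. Then $\delta(G')\le\delta(G)$ and
\[
0\le\nu(G)-\E\,\nu(G')\le O(M^2u)\,\nu(G),\qquad |D(G)-\E\,D(G')|\le O(M^2u)\,w(G).
\]
\end{lemma}
\begin{proof}
The claim about the deficit holds because active edges are short. Let $F$ be $\nu$ or $D$. If $v\in T\subsetneq G_f$, then \eqref{eq:A}, applied to $G$ and to $G/v$, gives
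\[
F(G)-F(G[f\to T])=2^{-|T|}F(G/T)=\tfrac12\big(F(G/v)-F(G[f\to T]/v)\big).
\]
The same holds for any trimming in place of $G$, provided that the trimmings involved are near. We can pass from $\Gout$ to $G$ by changes of this kind, so
\[
F(G)-\tfrac12F(G/v)=F(\Gout)-\tfrac12F(\Gout/v).
\]
Taking $F=\nu$ shows that $\nu(\Gout)\le2\nu(G)$. Since $G/v=\Gin/v$, the identity can be rewritten as
\begin{equation}\label{eq:brackets}
F(G)-\E F(G')=\tfrac12\big[F(\Gout)-F(\Gout/v)\big]-\tfrac12\big[F(\Gin)-F(\Gin/v)\big].
\end{equation}
In both $\Gout$ and $\Gin$, every edge that contains $v$ equals the corresponding edge of $B$. So Lemma~\ref{lem:shrink} applies to each bracket with $\beta\le\Delta2^{1-k}+2M^2u=O(M^2u)$. With \eqref{eq:deficit}, this gives both upper bounds.

For the lower bound, take $F=\nu$ and expand each bracket by \eqref{eq:A}, removing $v$ from one edge at a time. Every edge that is changed in the second bracket is changed in the same way in the first. Treat these common edges first, and in the same order. As $\Gin\preceq\Gout$ and $\nu$ is monotone, each term of the second bracket is at most the corresponding term of the first. The remaining terms of the first bracket are non-negative.
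\end{proof}

\subsection{The extremal trimming is sparse}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Write $G=G^*$. We show that each possible failure of sparseness implies $|D(G)|<w(G)$, contrary to \eqref{eq:max}.

\emph{A long trimmed edge.} Restore this edge to its value in $H$, and call the result $G^\circ$. Then $\delta(G^\circ)\le\delta(G)-3u/k$. Lemma~\ref{lem:shrink} applies to $G\preceq G^\circ$ with $\beta\le u2^{-\sqrt k}$. In particular, $\nu(G^\circ)\le\nu(G)/(1-\beta)$. Together with \eqref{eq:near} for $G^\circ$, this gives
\[
|D(G)|\le\big(\e^{-3\alpha u/k}+O(u2^{-\sqrt k})\big)\,w(G)<w(G).
\]

So all trimmed edges are short. In the remaining two cases we decouple with base $H$, which is $1$-sparse. We only decouple vertices of a single trimmed edge $T$ of $G$. Every trimming that arises is then $\succeq G/T$, and so is near by \eqref{eq:span}. By Lemma~\ref{lem:decouple} and concavity of $t^{1-\alpha}$, a decoupling does not increase the expectation of $\nu$, of $\nu^{1-\alpha}$ or of $w$.

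\emph{A vertex in more than $k^2$ trimmed edges.} Decouple this vertex. We have $\nu(\Gout)\geq\nu(G)$ and $\delta(\Gout)\le\delta(G)-k^2u$. Hence
\[
\E\,w(G')\le\big(1-\tfrac12(1-\e^{-\alpha k^2u})\big)w(G)\le(1-\alpha k^2u/4)\,w(G).
\]
By Lemma~\ref{lem:decouple} and \eqref{eq:near}, $|D(G)|\le\E\,w(G')+O(u)w(G)<w(G)$.

\emph{A trimmed edge $T$ with $2^{-|T|}>k^2u$.} Decouple the vertices of $T$ one after another, and call the result $G'$. With probability $2^{-|T|}$ this edge becomes empty, and then $\nu(G')=0$. By H\"older's inequality,
\[
\E\,w(G')\le\e^{\alpha\delta(G)}(1-2^{-|T|})^{\alpha}\big(\E\,\nu(G')\big)^{1-\alpha}\le(1-\alpha k^2u)\,w(G).
\]
There were at most $k$ decouplings, so $|D(G)|\le\E\,w(G')+O(ku)w(G)<w(G)$.
\end{proof}

\subsection{The recursion}

Even if $G$ is sparse, $G/T$ need not be. We now replace $G/T$ by a random sparse trimming, at a small cost, and obtain a recursion for $x$ and $y$.

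\begin{lemma}\label{lem:rec}
Let $(G,T)$ be a pair of level $j\le N$, with numbers $x,y$. Put $M=M_j$, $\lambda=2^{-|T|}$ and $\ell_0=\Delta2^{|T|-k}$. There are a random $z\in[0,1]$ and a random list of at most $(1+o(1))\Delta$ pairs $(G^{(i-1)},T_i)$ of level $j+1$, with numbers $x_i,y_i$, such that the following hold.
\begin{enumerate}
\item[(a)] If $z=0$, the list is empty. Otherwise $\sum_ix_i\le\ln(1/z)$.
\item[(b)] $x=\lambda\,\E z+O(\lambda M^{-2})$ and $y\le\e^{10\alpha}\lambda\,\E\big[z^{1-\alpha}\sum_iy_i\big]+O(\lambda M^{-2})$.
\item[(c)] If $|T|\le m-1$, then $\ell=\sum_i2^{-|T_i|}$ satisfies
\[
\E\ell\le\ell_0+O(M^{-2}),\qquad \E[z\ell]\le\ell_0\,\E z+O(M^{-2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use $G$ as the base.

\emph{Step 1: long edges.} Obtain $\widehat G$ from $G/T$ by resetting every long edge $G_f\setminus T$ to $G_f$. At most $k\Delta$ edges change. So Lemma~\ref{lem:shrink} applies to $G/T\preceq\widehat G$ with $\beta\le3k2^{-\sqrt k}\le M^{-2}$.

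All active edges of $\widehat G$ are short. Call an active edge \emph{old} if it was already trimmed in $G$, and \emph{new} otherwise. There are at most $kM$ old edges. A new edge comes from some $f$ with $|f\cap T|\geq m-1-\sqrt k$. Since $\sum_f|f\cap T|\le\Delta|T|$ and $T$ is short, there are at most $(1+o(1))\Delta$ active edges in all.

Let $U$ be the union of the active edges. By \eqref{eq:span},
\begin{equation}\label{eq:U}
s(G/(T\cup U))\le s(G/T)+O(k\Delta)\le s(G/T)+2^{3k/4}.
\end{equation}
Every trimming below lies between $G/(T\cup U)$ and $G$, and so is near.

\emph{Step 2: clean-up.} Start from $\widehat G$ and repeatedly apply the first applicable rule.
\begin{enumerate}
\item[(i)] If some edge is empty, stop.
\item[(ii)] If some vertex lies in more than $M^5/2$ active edges, decouple it.
\item[(iii)] If some active edge $S$ has $2^{-|S|}>M^5u$, decouple the vertices of $S$ one after another.
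\item[(iv)] Stop.
\end{enumerate}
Let $G'$ be the final trimming, and put $z=\nu(G')/\nu(G)$.

The total size of the active edges starts at $O(k\Delta)$ and falls with each use of (ii) or (iii). So the process has bounded length, and (ii) is used $O(k\Delta/M^5)$ times. Each use of (iii) creates an empty edge with probability greater than $M^5u$. So the expected number of uses of (iii) is at most $1/(M^5u)$. In total, the expected number of decouplings is $O(k/(M^5u))$.

Every trimming visited has deficit at most $\delta(G)+9$ and $\nu$-value at most $\nu(G)$. We add up the errors from Step~1 and from Lemma~\ref{lem:decouple}, and use $k\le M$. This gives
\begin{equation}\label{eq:mix}
\nu(G/T)=\E\,\nu(G')+O(M^{-2})\nu(G),\qquad D(G/T)=\E\,D(G')+O(M^{-2})w(G).
\end{equation}
The first equation is the claim about $x$ in (b).

\emph{Step 3: the list.} If $G'$ has an empty edge, then $z=0$ and $D(G')=0$, and we take the empty list. Otherwise, pass from $G=G^{(0)}$ to $G'$ one active edge at a time, with $G^{(i)}=G^{(i-1)}[f_i\to T_i]$ and $T_i=G'_{f_i}$. Each $G^{(i)}$ is $M^5$-sparse, because $G$ is $M$-sparse and neither (ii) nor (iii) applies to $G'$. By \eqref{eq:U}, \eqref{eq:onestep} and induction on $i$, each $(G^{(i-1)},T_i)$ is a pair of level $j+1$. Moreover $z=\prod_i(1-x_i)>0$, which proves (a).

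Since $W(G^{(i)})\le W(G')$, equation \eqref{eq:onestep} also gives
\[
|D(G')-\Phi(G)\nu(G')|\le(1+o(1))\,w(G')\sum_iy_i\le\e^{10\alpha}\,w(G)\,z^{1-\alpha}\sum_iy_i.
\]
Together with \eqref{eq:mix} and $|\Phi(G)|\nu(G)\le2w(G)$, this completes the proof of (b).

\emph{Step 4: proof of (c).} For a trimming $J$ in the process, let $h(J)$ be the sum of $2^{-|J_f|}$ over its new active edges. The ratio $2^t/t$ is non-decreasing on the positive integers, so
\[
h(\widehat G)\le2^{-k}\sum_{f:f\cap T\neq\emptyset}2^{|f\cap T|}\le2^{-k}\,\frac{2^{|T|}}{|T|}\sum_f|f\cap T|\le\ell_0 .
\]
A decoupling changes $h$ to $h+t$ in the outcome ``in'' and to $h-t$ in the outcome ``out'', for some $t\geq0$. So $h$ is a martingale. The outcome ``in'' has the smaller value of $\nu$, and $\nu$ is a supermartingale by Lemma~\ref{lem:decouple}. Hence $\nu h$ is a supermartingale too. Therefore
\[
\E\,h(G')\le\ell_0,\qquad \E[z\,h(G')]\le\ell_0\,\nu(\widehat G)/\nu(G)=\ell_0\big(\E z+O(M^{-2})\big).
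\]
The old edges contribute at most $kM\cdot M^5u\le M^{-2}$ to $\ell$, so $\ell\le h(G')+M^{-2}$. Finally, $\ell_0\le\Delta u<3$ when $|T|\le m-1$.
\end{proof}

\subsection{Contraction}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Choose $\rho\in(0.9,1)$ so close to $1$ that
\begin{equation}\label{eq:rho}
\e^{\theta\xi-\rho q-1}<\rho\,\e^{\xi-q-1}\quad\text{for }q\in\{p,1\},\qquad\text{and}\qquad\e^{(\theta-\rho)/p}<\rho .
\end{equation}
This is possible because $\theta<1$. We take $\alpha$ small enough for the terms $O(\alpha)$ below to be absorbed by the slack in these inequalities.

Let $K_j$ be the least $K\geq0$ such that every pair of level $j$ satisfies both
\begin{align}
y&\le K\,(x+\xi u/a),\label{eq:I}\\
y&\le K\,(px+2^{-|T|}/a).\label{eq:II}
\end{align}
Let $K'_j\le K_j$ be the least constant for \eqref{eq:II} alone. By \eqref{eq:deficit} and \eqref{eq:near}, every pair satisfies
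\begin{equation}\label{eq:apriori}
y\le(2\e^{9\alpha}+2)\,2^{-|T|}\le7\cdot2^{-|T|}.
\end{equation}
So each $K_j$ is finite, and $K_j'\le7a\le16$.

We claim that $K_j\le\rho K_{j+1}+o(1)$ for $j\le N$. Fix a pair of level $j$, apply Lemma~\ref{lem:rec}, and write $K=K_{j+1}$ and $K'=K'_{j+1}$. Since $\lambda\le Mu$, the error terms $O(\lambda M^{-2})$ are both $o(\lambda)$ and $o(u)$. We use the following elementary facts, valid for $z\in[0,1]$ and real $t$ (by continuity at $z=0$):
\begin{equation}\label{eq:elem}
z\big(\ln(1/z)+t\big)\le\e^{t-1},\qquad z^{1-\alpha}\le z+\alpha,\qquad z^{1-\alpha}\ln(1/z)\le z\ln(1/z)+O(\alpha).
\end{equation}

\emph{Inequality \eqref{eq:II} for all $T$, and \eqref{eq:I} for $|T|\geq m$.} Applying \eqref{eq:I} to the pairs in the list gives $\sum_iy_i\le K(\ln(1/z)+\theta\xi+o(1))$. For $q\in\{p,1\}$, use \eqref{eq:elem} with $t=\theta\xi-\rho q$, and then \eqref{eq:rho}:
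\begin{align*}
y&\le K\lambda\Big(\E\big[z(\ln(1/z)+\theta\xi)\big]+O(\alpha)+o(1)\Big)+o(\lambda)\\
&\le K\Big(\rho qx+\lambda\big(\e^{\theta\xi-\rho q-1}+O(\alpha)+o(1)\big)\Big)+o(\lambda)\\
&\le(\rho K+o(1))\big(qx+\lambda\,\e^{\xi-q-1}\big).
\end{align*}
By \eqref{eq:const}, the case $q=p$ is \eqref{eq:II} with constant $\rho K+o(1)$. When $\lambda\le u$, the case $q=1$ gives \eqref{eq:I} with the same constant.

\emph{Inequality \eqref{eq:I} for $|T|=m-1$.} Here $\lambda=2u$ and $\ell_0=\theta a$. Applying \eqref{eq:II} to the list gives $\sum_iy_i\le K'(p\ln(1/z)+\ell/a)$. Use Lemma~\ref{lem:rec}(c), then \eqref{eq:elem} with $t=(\theta-\rho)/p$, and finally \eqref{eq:rho} and $2p/\e=\xi/a$:
\begin{align*}
y&\le K'\lambda\Big(\E\big[z(p\ln(1/z)+\theta)\big]+O(\alpha)+o(1)\Big)+o(u)\\
&\le K'\Big(\rho x+2u\big(p\,\e^{(\theta-\rho)/p-1}+O(\alpha)+o(1)\big)\Big)+o(u)\\
&\le(\rho K'+o(1))\,(x+\xi u/a).
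\end{align*}

\emph{Inequality \eqref{eq:I} for $|T|\le m-2$.} Here $\ell_0\le a/2$ and $\lambda\ell_0=\Delta2^{-k}=O(u)$. Since $x_i\le2^{-|T_i|}$, inequality \eqref{eq:II} gives $\sum_iy_i\le K'(p+1/a)\ell$. By \eqref{eq:elem}, Lemma~\ref{lem:rec}(c) and \eqref{eq:const},
\begin{align*}
y&\le\e^{10\alpha}K'(p+1/a)\,\lambda\big(\E[z\ell]+\alpha\,\E\ell\big)+o(u)\\
&\le K'\big(0.85\,\e^{10\alpha}x+O(\alpha u)+o(u)\big)+o(u)\\
&\le(\rho K'+o(1))\,(x+\xi u/a),
\end{align*}
provided that $\alpha$ is small enough. This proves the claim and fixes $\alpha$, independently of $N$.

It remains to start the induction at level $N$. There, \eqref{eq:II} holds with constant $16$. For $|T|\geq m$, inequality \eqref{eq:apriori} gives \eqref{eq:I} with constant $7a/\xi<32$. For $|T|\le m-1$, the last two cases above used only $K'_{N+1}\le16$. Hence $K_N\le32$, and so $K_0\le32\rho^N+o(1)$.

Choose $N$ with $32\rho^N<\alpha/4$. The lemma follows from \eqref{eq:I}, since $\xi<a$.
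\end{proof}

\section{Hardness for Approximate Counting}\label{sec:hard}

Consider a graph whose vertices are labelled \emph{light} or \emph{heavy}, with no two heavy vertices adjacent. As in \cite{BDK,BGGGS}, replace each vertex by a block of new vertices, and each graph edge by the union of its two blocks. We give light vertices blocks of size $m$, and heavy vertices blocks of size $m-1$. The resulting hypergraph has the same maximum degree, and its edges have size $k$ or $k+1$.

Record which blocks are fully occupied. This shows that, up to an explicit factor, the number of independent sets equals the hard-core partition function of the graph with activities
\[
\frac1{2^m-1}\sim u\quad\text{(light)},\qquad\frac1{2^{m-1}-1}\sim2u\quad\text{(heavy)}.
\]
Since $3.36\cdot2^{k/2}>2.3758/u$, it suffices to prove hardness for such graphs with maximum degree at most $2.3758/u$. We follow Sly's strategy \cite{Sly} of reducing from \textsc{Max-Cut} through a gadget with two phases. Put $\beta=10^{-4}$. A \emph{port} is a set of $\lfloor\beta/u\rfloor$ light vertices.

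\begin{lemma}\label{lem:gadget}
There are constants $0<q_2<q_1<1$ such that, for every integer $t\geq1$ and all sufficiently large odd $k$, there is a graph as above with the following properties.
\begin{enumerate}
\item It has maximum degree at most $2.3755/u$, and it has $6t$ disjoint ports, of which $3t$ are called positive and $3t$ negative.
\item In the hard-core model, the joint law of the events ``this port contains an occupied vertex'' is pointwise within a factor $2$ of $(Q_1+Q_2)/2$. Under $Q_1$ the events are independent, with probability $q_1$ for positive ports and $q_2$ for negative ports. Under $Q_2$ the two probabilities are exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A variational problem.} Let $h=0.665$ and $d=2.375$. For $(g,b)$ near $(1.71,1)$ and $x,x'\geq0$, define
\[
\varphi(x)=x+x\ln(b/x)+\frac{2h}{d}\,\e^{-dx},\qquad\Psi(x,x')=\varphi(x)+\varphi(x')-gxx'.
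\]
The function $\Psi$ attains its maximum, and does so only at interior points because $\varphi'(0^+)=+\infty$. We have $x\varphi''(x)=-1+2hdx\,\e^{-dx}<0$. So $\Psi$ has a unique critical point $(x_0,x_0)$ on the diagonal. It is given by $\varphi'(x_0)=gx_0$ and depends continuously on $(g,b)$.

At $(g,b)=(1.71,1)$, this equation reads $-\ln x=1.71x+1.33\,\e^{-2.375x}$. At $x=0.311$ the two sides are $1.1679\ldots$ and $1.1672\ldots$. At $x=0.312$ they are $1.1647\ldots$ and $1.1674\ldots$. So $0.311<x_0<0.312$. The function $gx+2hdx\,\e^{-dx}$ is increasing on this interval, and it exceeds $1.001$ at $0.311$. Hence $\varphi''(x_0)+g>0$. This says that $\Psi$ has positive second derivative at $(x_0,x_0)$ in the direction $(1,-1)$. It follows that, for all $(g,b)$ near $(1.71,1)$, no maximiser lies on the diagonal.

The value $\max\Psi$ is a convex function of $(g,\ln b)$, so it is differentiable almost everywhere. Fix a point of differentiability in the above neighbourhood with $gb+h<2.3754$ and $db<2.3754$. Every maximiser $(x,x')$ supplies the subgradient $(-xx',x+x')$. So all maximisers have the same sum and the same product. Thus there are exactly two of them, $(x_1,x_2)$ and $(x_2,x_1)$, with $x_1>x_2>0$. Put $q_i=1-\e^{-\beta x_i/b}$.

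\emph{The graph.} Let $n$ be a large constant. Take two classes $A^+,A^-$ of $\lfloor bn/u\rfloor$ light vertices each, and two classes $B^+,B^-$ of $\lfloor hn/(du)\rfloor$ heavy vertices each. Place the positive ports in $A^+$ and the negative ports in $A^-$. Independently, join each pair in $A^+\times A^-$ with probability $g/n$, and each pair in $A^+\times B^+$ or $A^-\times B^-$ with probability $d/n$.

Let $k\to\infty$ with $n$ fixed. By the Chernoff bound, with high probability all light degrees are $(gb+h+o(1))/u$ and all heavy degrees are $(db+o(1))/u$.

Fix the number of vertices to be chosen from each port and from the rest of each class. Let $i,i',j,j'$ be the totals in $A^+,A^-,B^+,B^-$. Almost all pairs of such choices are disjoint. So, by Chebyshev's inequality, the proportion of choices that are independent sets converges in probability to $(1-g/n)^{ii'}(1-d/n)^{ij+i'j'}$. The total weight of these choices is at most $C^{i+i'+j+j'}/(i!\,i'!\,j!\,j'!)$ for some $C=C(n)$, which is summable. By dominated convergence, the law of the occupation numbers converges in probability to a limit. After summing over $j$ and $j'$, this limit gives $(i,i')$ a probability proportional to
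\[
\frac{(bn)^{i+i'}}{i!\,i'!}\Big(1-\frac gn\Big)^{ii'}\exp\bigg(\frac{2hn}{d}\Big[\Big(1-\frac dn\Big)^{i}+\Big(1-\frac dn\Big)^{i'}\Big]\bigg).
\]
Given $(i,i')$, the occupied vertices of $A^\pm$ are placed independently. Each falls in any given port of its class with probability $\beta/(bn)$.

Now let $n\to\infty$. By Stirling's formula, the displayed weight is $\exp(n\Psi(i/n,i'/n)+o(n))$, uniformly for bounded $i/n$ and $i'/n$. It is always at most $\e^{O(n)}(bn)^{i+i'}/(i!\,i'!)$, so large values of $(i+i')/n$ are negligible. Thus $(i/n,i'/n)$ concentrates on the two maximisers, with equal mass by symmetry. At each maximiser, the occupation numbers of the ports tend to independent Poisson variables with means $\beta x_1/b$ and $\beta x_2/b$. So the law of the port events tends to $(Q_1+Q_2)/2$, which has full support. It remains to take $n$ large, and then $k$ large.
\end{proof}

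\begin{proof}[Proof of Theorem~\ref{thm:hard}]
There is an $\varepsilon_0>0$ such that approximating the maximum cut size $\mathrm{mc}(\Gamma)$ of a graph $\Gamma$ of maximum degree $3$ within a factor $1\pm\varepsilon_0$ is NP-hard \cite{AK}. Let $\Gamma$ have $r$ vertices and edge set $E$. We may assume that no vertex is isolated, so that $\mathrm{mc}(\Gamma)\geq r/4$.

Take a copy of the gadget for each vertex of $\Gamma$. For each edge of $\Gamma$, pair $t$ unused positive ports of one endpoint with $t$ unused positive ports of the other. Do the same with negative ports. Join each two paired ports by a complete bipartite graph. All degrees remain below $2.3758/u$.

Let $Z$ be the partition function of this graph, and let $Z_0$ be that of the gadget. Then $Z/Z_0^r$ is the probability, for independent gadgets, that no two paired ports both contain an occupied vertex. Put
\[
\kappa_0=(1-q_1^2)(1-q_2^2),\qquad\kappa_1=(1-q_1q_2)^2=\kappa_0+(q_1-q_2)^2.
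\]
By Lemma~\ref{lem:gadget}, $Z/Z_0^r$ is within a factor $2^r$ of
\[
2^{-r}\sum_{\tau\in\{1,2\}^r}\kappa_0^{t|E|}\,(\kappa_1/\kappa_0)^{t\,\mathrm{cut}(\tau)}.
\]
Consequently,
\[
\big|\ln Z-r\ln Z_0-t|E|\ln\kappa_0-t\,\mathrm{mc}(\Gamma)\ln(\kappa_1/\kappa_0)\big|\le2r.
\]
An estimate of $Z$ within a factor $\e^r$ therefore determines $\mathrm{mc}(\Gamma)$ to within $3r/(t\ln(\kappa_1/\kappa_0))$. For a large absolute constant $t$, this is less than $\varepsilon_0r/8$. For fixed $k$ the gadget is a fixed finite graph. So the reduction is deterministic, and the size of the hypergraph is linear in $r$.
\end{proof}

\section{The Uniqueness Threshold}\label{sec:nonuniq}

The equality cases of the inequalities in the proof of Lemma~\ref{lem:decay} suggest a tree with three types of node. We show that it loses uniqueness as soon as $\Delta u$ passes $a$.

\begin{proof}[Proof of Theorem~\ref{thm:uniq}, part 2]
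Let $X=(X_0,X_1,X_2)=(2a/\e,\,1,\,\xi)$. The numbers $\ln(a/X_1)=0.80\ldots$ and $\ln(a/X_2)=2-\xi=1.50\ldots$ lie strictly between $X_2$ and $X_0=1.64\ldots$. So we can choose $\theta\in(1,1+\varepsilon/c_*)$ and positive numbers $N_{i0},N_{i2}$, for $i=1,2$, such that
\[
N_{i0}+N_{i2}=\theta,\qquad N_{i0}X_0+N_{i2}X_2=\ln(a/X_i).
\]
Set $N_{01}=1$, and set all other $N_{ij}$ to $0$. Let $a_0=2a$ and $a_1=a_2=a$. Then $X$ is a fixed point of the order-reversing map
\[
F_i(Y)=a_i\exp\Big(-\sum_jN_{ij}Y_j\Big),\qquad i=0,1,2.
\]

In logarithmic coordinates, the Jacobian of $F$ at $X$ is $-J$, where $J_{ij}=N_{ij}X_j$. Let $\eta=(1+p,\,1+p,\,2)$. By \eqref{eq:const}, we have $X_j\eta_j=X_j+\xi$ for $j=0,2$, and $\eta_i=\ln(a/X_i)+\xi$ for $i=1,2$. Hence
\[
(J\eta)_0=\eta_0,\qquad(J\eta)_i=\ln(a/X_i)+\theta\xi>\eta_i\quad(i=1,2).
\]
After a slight decrease of $\eta_0$, we have $J\eta>\eta$ in every coordinate. For small $t>0$, the vectors $X^\pm$ given by $X_i^\pm=X_i\e^{\pm t\eta_i}$ therefore satisfy, in every coordinate,
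\begin{equation}\label{eq:osc}
F(X^-)>X^+>X^->F(X^+).
\end{equation}

Take an infinite rooted tree in which each node of type $i$ has $\lfloor N_{ij}a/u\rfloor$ children of type $j$. Give each node $v$ its own ordered block $B_v$ of vertices, of size $m-1$ for type $0$ and of size $m$ for types $1$ and $2$. For each child $v'$ of $v$, form an edge from $B_{v'}$ and the first $k-|B_{v'}|$ vertices of $B_v$. This is possible because no two nodes of type $0$ are adjacent. The hypergraph is $k$-uniform, and its maximum degree is at most $\theta a/u+1\le\Delta$.

Let $V_d$ be the union of the blocks at depths less than $d$. Let $P_v$ be the probability that $B_v$ is fully occupied in a uniform independent subset of the part of $V_d$ belonging to the subtree at $v$. Thus $P_v=0$ at depth $d$. At smaller depths, all but at most two of the configurations on $B_v$ impose no constraint on the children. Hence
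\[
P_v=(1+O(u))\,2^{-|B_v|}\prod_{v'}(1-P_{v'})=(1+O(u))\,2^{-|B_v|}\exp\Big(-\sum_{v'}P_{v'}\Big),
\]
where $v'$ ranges over the children of $v$.

For large $k$, the strict inequalities \eqref{eq:osc} absorb the error factor and the rounding. By induction, a node $v$ of type $i$ has $aP_v/u\le X_i^-$ at depths $d,d-2,\ldots$, and $aP_v/u\geq X_i^+$ at depths $d-1,d-3,\ldots$. So limit points along even $d$ and along odd $d$ give different probabilities to the event that the root block is fully occupied. They are distinct Gibbs measures.
\end{proof}

\end{document}
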